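\documentclass[11pt,leqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\E}{\mathfrak{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tetr}{tetr}

\title{Simple Engel groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every prime $p$ we construct an infinite simple $p$-group that is Engel and amenable. The proof combines a rapid length reduction on rooted trees of unbounded valency with an embedding theorem, in which an infinite finitely generated $p$-group takes over the role of the shift in Hall's wreath powers.
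\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that the following question has a positive answer.
\begin{description}
\item[Q1] Is there a non-abelian simple Engel group?
\end{description}
For elements $x,y$ of a group put $[x,_0\,y]=x$ and $[x,_{n+1}\,y]=[[x,_n\,y],y]$. The group is \emph{Engel} if for all $x,y$ there is some $n=n(x,y)$ with $[x,_n\,y]=1$. Such groups are also called nil-groups \cite{Plo04}, and \textbf{Q1} is the group-theoretic counterpart of the existence problem for simple nil rings, which was solved by Smoktunowicz \cite{Smo02}. It is also a weak form of a problem of Shunkov \cite[Problem 4.74]{Kou}, who asks whether an infinite $2$-group can be simple if any two of its elements generate a finite subgroup. We know of no earlier answer to \textbf{Q1}.

In a non-abelian simple group $G$, every element $g\neq1$ lies in $[\langle g\rangle^G,G]$. This is witnessed by a finitely generated subgroup, which then fails to be residually nilpotent. Thus \textbf{Q1} has no solution among finite, soluble, noetherian or compact groups, where the Engel condition forces local nilpotency, cf.\ \cite{Abd11,Med03,Rob72}. Finitely generated Engel groups that are not nilpotent were found by Golod \cite{Gol68} and, answering a question from \cite{FNT}, by Petschick \cite{Pet24}. Both constructions give residually nilpotent groups.

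Recall that a group is \emph{locally graded} if each of its non-trivial finitely generated subgroups has a proper subgroup of finite index. By a \emph{$p$-group} we mean a group all of whose elements have $p$-power order. Our main result reads as follows.

\begin{theorem}\label{thm:main}
For every prime $p$ there is a countably infinite simple $p$-group $G$ that is Engel, amenable and locally graded. It can be chosen to contain any given countable locally finite $p$-group, and such that, for every $g\neq1$, every element of $G$ is a product of at most $24$ conjugates of $g^{\pm1}$.
\end{theorem}

The number $n(x,y)$ cannot be bounded in such a group, since locally graded groups that satisfy an Engel law are locally nilpotent \cite{KR95}. Being infinite, simple and locally graded, $G$ is not finitely generated.

Even without the Engel condition, Theorem~\ref{thm:main} settles a second question to which we know no earlier answer.
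\begin{description}
\item[Q2] Is there an infinite simple amenable $p$-group?
\end{description}
Infinite simple $p$-groups are known from small cancellation theory, e.g.\ as Tarski monsters \cite{Ols82} or as sections of free Burnside groups \cite{Iva94}, but none of these is known to be amenable. The simple amenable groups of Juschenko and Monod \cite{JM13}, and the periodic ones of Nekrashevych \cite{Nek18}, contain all finite alternating groups. A finitely presented simple amenable group was recently announced in \cite{OAI26}. No example for \textbf{Q2} can be elementary amenable, because periodic elementary amenable groups are locally finite \cite{Cho80}.

Our construction forms extensions over and over, so we need a version of the Engel condition that survives this. Call a $p$-group $H$ \emph{stably Engel} if the wreath product $H\wr P$ is Engel for every finite $p$-group $P$. The first step is to find a stably Engel group that is not locally finite.

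\begin{theorem}\label{thm:seed}
For every prime $p$ there is a $3$-generated infinite residually finite $p$-group $\Lambda$ of subexponential growth that is stably Engel.
\end{theorem}

Here we use the key idea of Petschick's paper on small period growth \cite{Pet22}. The rooted groups are elementary abelian of rapidly increasing rank, and the non-trivial rooted sections of the directed generators are placed far from the spine, so that a word has to be very long to interact with both. The closest earlier work is \cite{Pet24}, where this mechanism is used to obtain Engel branch groups. What we add in Theorem~\ref{thm:seed} is the stability under wreath products, together with control of the growth.

The second step is a general embedding theorem. Call a class of groups \emph{closed} if it is closed under subgroups and extensions, and contains every group whose finitely generated subgroups all belong to it.

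\begin{theorem}\label{thm:embedding}
Let $\X$ be a closed class of $p$-groups that contains an infinite group with a finite symmetric generating set $S$. Then every countable group in $\X$ embeds into a countably infinite simple group $G\in\X$ in which, for every $g\neq1$, every element is a product of at most $4|S|$ conjugates of $g^{\pm1}$.
\end{theorem}

Consequently, a closed class of $p$-groups contains a non-abelian simple group if and only if not all of its members are locally finite. The proof builds on the wreath powers of P.~Hall \cite{Hal62}. These yield characteristically simple $p$-groups, but the automorphism that moves their normal subgroups has infinite order. We imitate this automorphism by means of a Busemann function on a periodic group. That a periodic group can follow a shift locally is reminiscent of the embeddings into topological full groups in \cite{MB15,Nek18}.

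\subsection*{Organisation}
Section~\ref{sec:prelim} shows that stably Engel groups form a closed class and gives a criterion for recognising them. Theorem~\ref{thm:seed} is proved in Section~\ref{sec:seed}, and Theorems~\ref{thm:embedding} and~\ref{thm:main} in Section~\ref{sec:simple}. In Section~\ref{sec:fg} we place the simple groups inside finitely generated Engel groups. The last section lists what remains open.

\section{Stably Engel groups and rooted trees}\label{sec:prelim}

Fix a prime $p$. Groups act on the right, $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. For a finite group $P$, we write $H\wr P=H^P\rtimes P$ for the regular wreath product. By the Krasner--Kaloujnine theorem \cite{KK51}, a group with a normal subgroup $N$ and finite quotient $P$ embeds into $N\wr P$.

A closed class contains all direct sums of its members, and all unions of chains of its members. The amenable groups form a closed class. So do the locally graded groups, because a finitely generated subgroup of an extension either lies in the normal subgroup or has non-trivial image in the quotient.

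\begin{lemma}\label{lem:closed}
The stably Engel $p$-groups form a closed class.
\end{lemma}

\begin{proof}
The property passes to subgroups. It is detected by finitely generated subgroups, since any two elements of $H\wr P$ lie in $H_0\wr P$ for some finitely generated $H_0\leq H$.

Let $N\trianglelefteq H$ be such that $N$ and $H/N$ are stably Engel $p$-groups. Let $P$ be a finite $p$-group and let $x,y\in H\wr P$. The quotient of $H\wr P$ by $N^P$ is the Engel group $(H/N)\wr P$, so $z=[x,_n\,y]$ lies in $N^P$ for some $n$. Since $H\wr P$ is a $p$-group, $K=N^P\langle y\rangle$ is an extension of $N^P$ by a finite cyclic $p$-group $C$. Thus $K$ embeds into $N^P\wr C$, and hence into $(N\wr C)^P$. The latter is a finite direct product of Engel groups, so it is Engel. Therefore $[x,_{n+m}\,y]=[z,_m\,y]=1$ for some $m$.
\end{proof}

Write $\E_p$ for the class of amenable, locally graded, stably Engel $p$-groups. It is closed and contains the finite $p$-groups, hence all locally finite $p$-groups. Taking $P=1$ in the definition shows that its members are Engel.

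A \emph{length function} on a group is a map $\|\cdot\|$ to $\N$ with $\|1\|=0$, $\|g^{-1}\|=\|g\|$ and $\|gh\|\leq\|g\|+\|h\|$. Non-trivial elements may have length zero. The following criterion compares the length of an iterated commutator with its depth in a normal series, as is done in \cite{Pet24}. The hypothesis leaves enough room to absorb any finite $p$-group on top.

\begin{prop}\label{prop:criterion}
Let $\Lambda$ be a group with a length function, and let $\Lambda=N_0\geq N_1\geq\cdots$ be normal subgroups such that each $N_i/N_{i+1}$ is an elementary abelian $p$-group. Suppose that, for infinitely many $\ell$, the subgroup $N_\ell$ contains no non-trivial element of length at most $2^{p^{4\ell}}$. Then $\Lambda$ is a stably Engel $p$-group.
\end{prop}

\begin{proof}
Let $P$ be a group of order $p^c$ and put $W=\Lambda\wr P$. For $f\in\Lambda^P$ and $\pi\in P$, define $\|f\pi\|$ to be the largest length of a coordinate of $f$. This is a length function on $W$.

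Let $x,y\in W$ and put $C=\|x\|+2\|y\|$. Since $\|[z,y]\|+2\|y\|\leq2(\|z\|+2\|y\|)$ for all $z\in W$, we have
\[
\|[x,_n\,y]\|\leq2^nC\qquad\text{for all }n.
\]
Choose $\ell$ as in the hypothesis, so large that $\ell>c$ and $C\leq2^{p^{3\ell}}$. Put $q=p^{c+\ell}$ and $n=(c+\ell)q$. Then $q\leq n\leq p^{3\ell}$.

A chief series of $P$, followed by the subgroups $N_i^P$, gives a normal series of $W/N_\ell^P$ with $c+\ell$ elementary abelian factors. In particular, this quotient has exponent dividing $q$. On each factor, commutation with $y$ is the $\F_p$-linear map $y-1$, and $(y-1)^q=y^q-1=0$. It follows that both $x^q$ and $[x,_n\,y]$ belong to $N_\ell^P$. Both have length at most $2^nC\leq2^{p^{4\ell}}$, so all their coordinates are trivial. Hence $W$ is an Engel $p$-group.
\end{proof}

We apply this to groups acting on trees. Given finite sets $X_0,X_1,\dots$, the rooted tree of type $(X_0,X_1,\dots)$ has as its $i$th \emph{layer} the strings $x_0\dots x_{i-1}$ with $x_j\in X_j$. The \emph{section} $g|_u$ of an automorphism $g$ at a vertex $u$ is defined by $(uv).g=(u.g)(v.g|_u)$, and it satisfies
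\begin{equation}\label{eq:section}
(gh)|_u=g|_u\,h|_{u.g}.
\end{equation}
An automorphism is determined by its action on a layer together with its sections at that layer. It is \emph{rooted} if its sections at the first layer are trivial. For a group $\Lambda$ of automorphisms, $\St_\Lambda(i)$ denotes the pointwise stabiliser of the $i$th layer.

\section{Distant sections and the proof of Theorem~\ref{thm:seed}}\label{sec:seed}

The group $\Lambda$ will be a spinal group in the sense of \cite{BGS03}. Let $V=\F_p^2$, and choose non-zero linear forms $\chi_0,\dots,\chi_p$ on $V$ whose kernels are the $p+1$ lines of $V$.

We call the non-negative integers \emph{levels} and divide them into consecutive \emph{blocks}. For $k\geq1$, the $k$th block consists of $k$ \emph{wide} levels, followed by $p+1$ \emph{narrow} levels, which have the \emph{types} $0,1,\dots,p$ in this order. We define $\F_p$-vector spaces $A_n$, each with a fixed basis, and linear maps $\varphi_{n,x}\colon V\to A_{n+1}$ for $x\in A_n\setminus\{0\}$. Put $A_0=\F_p$, and write $\one$ for the vector of $A_n$ all of whose coordinates are $1$.
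\begin{itemize}
\item If $n$ is wide, then $A_{n+1}$ is the direct sum of copies of $V$ indexed by $A_n\setminus\{0\}$, with the obvious basis, and $\varphi_{n,x}$ is the inclusion of the copy with index $x$.
\item If $n$ is narrow of type $j$, then $A_{n+1}=\F_p$. We put $\varphi_{n,\one}=\chi_j$, and $\varphi_{n,x}=0$ for $x\neq\one$.
\end{itemize}
In both cases the images of the maps $\varphi_{n,x}$ span $A_{n+1}$. At the first level of each block we have $A_n=\F_p$.

Let $T_n$ be the rooted tree of type $(A_n,A_{n+1},\dots)$. The group $A_n$ acts on it by rooted automorphisms, translating the first letter. For $v\in V$, let $b_n(v)$ be the automorphism of $T_n$ that fixes the first layer and has the sections
\[
b_n(v)|_0=b_{n+1}(v),\qquad b_n(v)|_x=\varphi_{n,x}(v)\quad\text{for }x\neq0.
\]
Each $b_n$ is a homomorphism. We put
\[
\Lambda_n=\langle A_n\cup b_n(V)\rangle\qquad\text{and}\qquad\Lambda=\Lambda_0.
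\]
The group $\Lambda$ has three generators, and the sections of elements of $\Lambda_n$ at the $i$th layer lie in $\Lambda_{n+i}$.

\begin{lemma}\label{lem:basic}
The group $\Lambda$ is infinite and residually finite, and each quotient $\St_\Lambda(i)/\St_\Lambda(i+1)$ is an elementary abelian $p$-group.
\end{lemma}

\begin{proof}
The $A_n$-conjugates of the elements $b_n(v)$ fix the first layer, and their sections at $0$ generate $\Lambda_{n+1}$. As $A_n$ is transitive on the first layer of $T_n$, induction shows that $\Lambda$ is transitive on every layer. So it is infinite. The layer stabilisers have finite index and trivial intersection. Finally, every element of $\Lambda_i$ acts on the first layer of $T_i$ by a translation, so $\St_\Lambda(i)/\St_\Lambda(i+1)$ embeds into a direct power of $A_i$.
\end{proof}

A \emph{word of level $n$} is a finite sequence $w=(w_1,\dots,w_t)$, each term of which is either a \emph{rooted letter} from $A_n$ or a \emph{directed letter} from $V$. Reading a directed letter $v$ as $b_n(v)$, the word represents an element $g\in\Lambda_n$. Let $\|g\|$ be the least number of directed letters in a word representing $g$. This is a length function on $\Lambda_n$.

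For $x\in A_n$, the \emph{positions} of $x$ along $w$ are the vectors $x_0,\dots,x_t$, where $x_i$ is the sum of $x$ and all rooted letters among $w_1,\dots,w_i$. Define a word $w|_x$ of level $n+1$ as follows. Delete the rooted letters of $w$. Keep a directed letter $w_i$ if $x_i=0$, and replace it by the rooted letter $\varphi_{n,x_i}(w_i)$ otherwise. By \eqref{eq:section}, the word $w|_x$ represents $g|_x$. Iterating, we obtain a word $w|_u$ for every vertex $u$ of $T_n$.

For fixed $i$, the map $x\mapsto x_i$ is a bijection. Hence, on each layer, every directed letter of $w$ survives as a directed letter in exactly one of the words $w|_u$. In particular, if $u$ ranges over any one layer of $T_n$, then
\begin{equation}\label{eq:sum}
\sum_u\|g|_u\|\leq\|g\|.
\end{equation}

Let $m_k$ be the last wide level of the $k$th block, and put $R_k=\dim A_{m_k+1}$. The next lemma is our version of the two-layer length reduction of \cite{Pet22}. The wide level $m_k$ produces only rooted letters with few non-zero coordinates, while on the following level the two vertices that matter, $0$ and $\one$, differ in all $R_k$ coordinates.

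\begin{lemma}\label{lem:distant}
If $g\in\St_\Lambda(m_k+5)$ and $\|g\|<R_k/2$, then $g=1$.
\end{lemma}

\begin{proof}
Write $m=m_k$ and let $u$ be a vertex of the $m$th layer. By \eqref{eq:sum}, the section $g|_u$ is represented by a word $w$ with fewer than $R_k/2$ directed letters. Let $x\in A_m$. The word $w|_x$ has fewer than $R_k/2$ letters altogether. Since $m$ is wide, each of its rooted letters has at most two non-zero coordinates. Thus, for any $y\in A_{m+1}$, two positions of $y$ along $w|_x$ differ in fewer than $R_k$ coordinates. In particular, $0$ and $\one$ do not both occur among these positions.

The level $m+1$ is narrow. If $0$ does not occur, then $w|_{xy}$ has no directed letters. If $\one$ does not occur, then all rooted letters of $w|_{xy}$ are zero. Therefore
\[
h:=g|_{uxy}\in A_{m+2}\cup b_{m+2}(V).
\]
By assumption, $h$ fixes the first three layers of $T_{m+2}$. If $h$ is rooted, it is trivial. Suppose that $h=b_{m+2}(v)$. The levels $m+2$ and $m+3$ are narrow of types $1$ and $2$, so the sections of $h$ at the vertices $\one$ and $0\one$ are the rooted automorphisms $\chi_1(v)$ and $\chi_2(v)$. Both must be trivial, which gives $v=0$.

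So $g$ fixes the layer $m+2$ and has trivial sections there. Hence $g=1$.
\end{proof}

The narrow levels also keep the growth small. We use Grigorchuk's method of counting inactive letters \cite{Gri85}.

\begin{lemma}\label{lem:contraction}
Let $n$ be a narrow level of type $0$, and let $L$ be the layer $p+1$ of $T_n$. Then every $g\in\Lambda_n$ satisfies
\[
\sum_{u\in L}\|g|_u\|\leq\frac{p}{p+1}\,\|g\|+|L|.
\]
\end{lemma}

\begin{proof}
Let $w$ be a word for $g$ with $r=\|g\|$ directed letters. The kernels of $\chi_0,\dots,\chi_p$ cover $V$, so for some $j$ at most $pr/(p+1)$ of these letters lie outside the kernel of $\chi_j$.

The words $w|_u$ with $u$ in the $j$th layer contain, taken together, each directed letter of $w$ exactly once. Their level is narrow of type $j$. On passing to the next layer, a directed letter $v$ therefore produces one rooted letter $\chi_j(v)$, and otherwise only rooted letters equal to zero. So the words $w|_u$ with $u$ in the layer $j+1$ contain at most $pr/(p+1)$ non-zero rooted letters in total.

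A word with $e$ non-zero rooted letters represents an element of length at most $e+1$, because adjacent directed letters can be merged. This proves the asserted bound for the sum over the layer $j+1$. By \eqref{eq:sum}, the sum over $L$ is no larger.
\end{proof}

\begin{lemma}\label{lem:growth}
The group $\Lambda$ has subexponential growth.
\end{lemma}

\begin{proof}
Let $\gamma_n(r)$ be the number of $g\in\Lambda_n$ with $\|g\|\leq r$. This function is submultiplicative and at most $|A_n|^{r+1}p^{2r}$. Hence the limit $\kappa_n=\lim_r\frac1r\log\gamma_n(r)$ exists, and $\kappa_n\leq3\log p$ whenever $n$ is the first level of a block.

Suppose that $\sum_u\|g|_u\|\leq\eta\|g\|+C$ for all $g\in\Lambda_n$, where $u$ ranges over the $t$th layer and $\eta,C$ are constants. We claim that $\kappa_n\leq\eta\kappa_{n+t}$. An element of length at most $r$ is determined by its action on this layer and its sections there. There are boundedly many possibilities for the action, and polynomially many in $r$ for the list of lengths of the sections. Given $\varepsilon>0$ and such a list, the number of possibilities for the sections is at most a constant multiple of $\exp((\kappa_{n+t}+\varepsilon)(\eta r+C))$. The claim follows.

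By \eqref{eq:sum} we have $\kappa_n\leq\kappa_{n+1}$ for all $n$. By Lemma~\ref{lem:contraction} we have $\kappa_n\leq\frac p{p+1}\kappa_{n+p+1}$ if $n$ is narrow of type $0$. Passing through $k$ blocks yields $\kappa_0\leq(\frac p{p+1})^k\cdot3\log p$, so $\kappa_0=0$. Since $\|g\|$ is at most the word length of $g$ with respect to $A_0\cup b_0(V)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:seed}]
In view of Lemmas~\ref{lem:basic} and~\ref{lem:growth}, it remains to verify the hypothesis of Proposition~\ref{prop:criterion} for the subgroups $N_i=\St_\Lambda(i)$.

Define $\tetr(0)=1$ and $\tetr(k+1)=2^{\tetr(k)}$. A wide level replaces the dimension $d\geq1$ by $2(p^d-1)\geq2^d$. Hence $R_k\geq\tetr(k)$. On the other hand, $\ell_k=m_k+5$ tends to infinity and is bounded by a quadratic polynomial in $k$. Therefore
\[
2^{p^{4\ell_k}}<R_k/2
\]
for all large $k$. By Lemma~\ref{lem:distant}, the hypothesis holds for all these $\ell_k$.
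\end{proof}

\section{Wreath powers and the proof of Theorem~\ref{thm:main}}\label{sec:simple}

Let $\X$ be a closed class of $p$-groups, and let $\Lambda\in\X$ be any infinite group with a finite symmetric generating set $S$. Then $\X$ contains the group of order $p$, and hence all finite $p$-groups.

Our task is to enlarge a group $H\in\X$, without leaving $\X$, so that one given element enters the normal closure of another. We start by recalling Hall's wreath power of $H$ over $\Z$, cf.\ \cite{Hal62}. Let $\Omega$ be the set of finitely supported functions $\omega\colon\Z\to H$, and put
\[
\Omega_i=\{\omega\in\Omega\mid\omega(j)=1\text{ for all }j\geq i\}.
\]
For $h\in H$ and $i\in\Z$, let $h^{[i]}$ be the permutation of $\Omega$ that multiplies $\omega(i)$ on the right by $h$ if $\omega\in\Omega_{i+1}$, and fixes all points outside $\Omega_{i+1}$. The map $h\mapsto h^{[i]}$ is an isomorphism onto a subgroup $H^{[i]}$ of $\Sym(\Omega)$. Put
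\[
M=\langle H^{[i]}\mid i\in\Z\rangle.
\]
Shifting the coordinates of $\Omega$ induces an automorphism $\sigma$ of $M$ with $\sigma(h^{[i]})=h^{[i+1]}$.

\begin{lemma}\label{lem:hall}
The group $M$ belongs to $\X$. For all $g,u,v\in H$ with $g\neq1$ and all $i\in\Z$,
\begin{equation}\label{eq:double}
\bigl[[g^{[i+1]},u^{[i]}],v^{[i]}\bigr]=[u,v]^{[i]}.
\end{equation}
\end{lemma}

\begin{proof}
For $a\leq b$ put $M_{a,b}=\langle H^{[a]},\dots,H^{[b]}\rangle$. It is enough to show that these groups lie in $\X$, and we use induction on $b-a$. We have $M_{a,a}\cong H$. For $a<b$, the group $M_{a,b-1}$ fixes all points outside $\Omega_b$. The sets $\Omega_b.h^{[b]}$ with $h\in H$ are pairwise disjoint, as they are distinguished by the coordinate $b$. So the $H^{[b]}$-conjugates of $M_{a,b-1}$ generate their direct sum $D$, which lies in $\X$. Elements of $D$ never change the coordinate $b$, hence $M_{a,b}=D\rtimes H^{[b]}\in\X$.

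For \eqref{eq:double}, write $\gamma=g^{[i+1]}$, $x=u^{[i]}$ and $y=v^{[i]}$. Both $x$ and $y$ are supported in $\Omega_{i+1}$, whereas $(x^{-1})^\gamma$ is supported in the disjoint set $\Omega_{i+1}.\gamma$. So $(x^{-1})^\gamma$ commutes with $x$ and $y$. Since $[\gamma,x]=(x^{-1})^\gamma x$, we obtain $[[\gamma,x],y]=[x,y]$.
\end{proof}

By \eqref{eq:double}, the normal closure of $g^{[0]}$ in $M\rtimes\langle\sigma\rangle$ contains the derived subgroup of $H^{[0]}$. But this semidirect product is not periodic. As a substitute for $\sigma$ we use a height function on $\Lambda$ along which one can always climb.

\begin{lemma}\label{lem:busemann}
There are a function $\beta\colon\Lambda\to\Z$ and a partition of $\Lambda$ into possibly empty sets $U_s$, indexed by $s\in S$, such that
\begin{enumerate}
\item $|\beta(\lambda s)-\beta(\lambda)|\leq1$ for all $\lambda\in\Lambda$ and $s\in S$,
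\item $\beta(\lambda s)=\beta(\lambda)+1$ for all $s\in S$ and $\lambda\in U_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d$ be the metric of the Cayley graph with edges $\{\lambda,\lambda s\}$. This graph is infinite, connected and locally finite, so it contains a geodesic ray $1=\rho_0,\rho_1,\dots$. The integers $n-d(\lambda,\rho_n)$ are non-decreasing in $n$ and bounded above by $d(1,\lambda)$. Let $\beta(\lambda)$ be their eventual value. Then (1) holds by the triangle inequality.

Fix $\lambda$. For each large $n$ there is some $s\in S$ with $d(\lambda s,\rho_n)=d(\lambda,\rho_n)-1$. One $s$ occurs for infinitely many $n$, and it satisfies $\beta(\lambda s)=\beta(\lambda)+1$. Place $\lambda$ in $U_s$ for one such $s$.
\end{proof}

\begin{prop}\label{prop:step}
Let $H\in\X$ and $g,h\in H$ with $g\neq1$. There is a group $H^*\in\X$ containing $H$ in which $h$ is a product of $4|S|$ conjugates of $g^{\pm1}$.
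\end{prop}

\begin{proof}
We first make $h$ a commutator, in the manner of \cite{NN59}. Let $q$ be the order of $h$, and embed $H$ diagonally into $H\wr(\Z/q\Z)\in\X$. Let $v$ be the generator of the top group that acts by $f^v(i)=f(i-1)$, and define $u(i)=h^{-i}$. Then $[u,v]$ is the constant function $h$. So we may assume that $h=[u,v]$ with $u,v\in H$.

Let $M$ and $\sigma$ be as above, and take $\beta$ and the sets $U_s$ from Lemma~\ref{lem:busemann}. For a function $f\colon\Lambda\to M$ define
\[
\widetilde f(\lambda)=\sigma^{-\beta(\lambda)}(f(\lambda)).
\]
The map $f\mapsto\widetilde f$ is an automorphism of the group $M^\Lambda$ of all functions. Let $B$ be the subgroup of those $f$ for which $\widetilde f$ takes only finitely many values. Given $f_1,\dots,f_t\in B$, there is a finite partition of $\Lambda$ on whose parts all $\widetilde f_i$ are constant. Thus $\langle f_1,\dots,f_t\rangle$ embeds into a finite direct power of $M$. By Lemma~\ref{lem:hall}, we have $B\in\X$.

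The group $\Lambda$ acts on $M^\Lambda$ by $f^\mu(\lambda)=f(\lambda\mu^{-1})$, and
\[
\widetilde{f^\mu}(\lambda)=\sigma^{\beta(\lambda\mu^{-1})-\beta(\lambda)}\bigl(\widetilde f(\lambda\mu^{-1})\bigr).
\]
For fixed $\mu$, the exponent is bounded by Lemma~\ref{lem:busemann}(1). So $B$ is invariant under $\Lambda$, and we may form
\[
H^*=B\rtimes\Lambda\in\X.
\]
We embed $H$ into $B$ by $\iota(x)(\lambda)=x^{[\beta(\lambda)]}$.

For $s\in S$, let $u_s$ and $v_s$ be the functions that agree with $\iota(u)$ and $\iota(v)$ on $U_s$ and are trivial elsewhere. They belong to $B$. Let $g_s=\iota(g)^{s^{-1}}$, which is a conjugate of $\iota(g)$ in $H^*$. By Lemma~\ref{lem:busemann}(2),
\[
g_s(\lambda)=\iota(g)(\lambda s)=g^{[\beta(\lambda)+1]}\qquad\text{for }\lambda\in U_s.
\]
Now \eqref{eq:double} shows that $[[g_s,u_s],v_s]$ agrees with $\iota([u,v])$ on $U_s$. It is trivial outside $U_s$, because $u_s$ is. As the sets $U_s$ partition $\Lambda$, we conclude that
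\[
\iota(h)=\prod_{s\in S}[[g_s,u_s],v_s].
\]
Each factor is a product of four conjugates of $g_s^{\pm1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embedding}]
If $H$ is countable, we may take $H^*$ in Proposition~\ref{prop:step} to be countable, by passing to the subgroup generated by $H$ and the finitely many conjugating elements. Enumerate the pairs $(g,h)\in H\times H$ with $g\neq1$, apply the proposition to them one after the other, and take the union. This gives a countable group $H^+\in\X$ containing $H$ such that, for each of these pairs, $h$ is a product of $4|S|$ conjugates of $g^{\pm1}$ in $H^+$.

Now let $H\in\X$ be the given countable group. Put $G_0=H\times\Lambda$ and $G_{n+1}=G_n^+$. The union $G$ of this chain is countably infinite and lies in $\X$. Any two of its elements lie in some $G_n$, so $G$ has the required property. In particular, it is simple.
\end{proof}

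\begin{proof}[Proof of Theorem~\ref{thm:main}]
The group $\Lambda$ of Theorem~\ref{thm:seed} is amenable, since it has subexponential growth, and locally graded, since it is residually finite. Thus it belongs to the closed class $\E_p$. It has a symmetric generating set with at most six elements. Apply Theorem~\ref{thm:embedding} to $\E_p$ and the given countable locally finite $p$-group.
\end{proof}

\section{Finitely generated overgroups}\label{sec:fg}

Although our simple groups are not finitely generated, they occur inside finitely generated Engel groups. The argument uses sparsely supported functions, as in \cite{NN59}; see \cite{Phi77} for such embeddings of periodic groups.

\begin{cor}
Every countable group in $\E_p$, and in particular every countable locally finite $p$-group, embeds into a $5$-generated amenable Engel $p$-group that has a non-abelian minimal normal subgroup.
\end{cor}

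\begin{proof}
By Theorem~\ref{thm:embedding}, it suffices to treat a countably infinite simple group $G\in\E_p$. Choose $a\in G$ of order $p$, and list its conjugates as $a_1,a_2,\dots$. They generate $G$. Let $\Lambda$ be the group of Theorem~\ref{thm:seed}, with word length $|\cdot|$, and choose $\lambda_1,\lambda_2,\dots\in\Lambda$ with $|\lambda_{i+1}|\geq|\lambda_i|+i$. Define $\delta,f\in G^\Lambda$ by $\delta(1)=a$ and $f(\lambda_i)=a_i$, all other values being trivial. Put
\[
W=\langle\delta,f,\Lambda\rangle\leq G^\Lambda\rtimes\Lambda.
\]
Then $W=D\rtimes\Lambda$, where $D$ is generated by the $\Lambda$-conjugates of $\delta$ and $f$.

If $\mu\neq\nu$, the equation $\lambda_i\mu=\lambda_j\nu$ forces $i\neq j$ and $\max\{i,j\}\leq|\mu|+|\nu|+1$. So the supports of $f^\mu$ and $f^\nu$ have finite intersection. Let $F\subseteq\Lambda$ be finite. There is a finite set $E\subseteq\Lambda$ outside of which the functions $\delta^\mu$ with $\mu\in F$ are trivial and the functions $f^\mu$ with $\mu\in F$ have disjoint supports. The group generated by these functions therefore embeds into the direct product of $G^E$ and a finite elementary abelian $p$-group. Hence $D\in\E_p$, and so $W\in\E_p$.

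The function $f^{\lambda_i^{-1}}$ takes the value $a_i$ at $1$. Conjugating $\delta$ by products of these functions, we obtain every conjugate of $a$ as the value of a function in $W$ supported at $1$. Thus $W$ contains the direct sum $\bigoplus_\Lambda G$, as a normal subgroup. It is minimal normal, because $G$ is non-abelian simple and $\Lambda$ permutes the summands transitively.
\end{proof}

\section{Open questions}

Our method cannot produce a finitely generated simple group, since the locally graded groups form a closed class and $\Lambda$ belongs to it. This leaves the finitely generated form of \textbf{Q2}.
\begin{description}
\item[Q3] Is there an infinite finitely generated simple amenable $p$-group? Can it be Engel?
\end{description}
We also do not settle Shunkov's problem. The obstruction is that its finiteness condition, unlike the Engel condition for $\Lambda$, is destroyed by wreath products. Indeed, place the three generators of $\Lambda$ in three coordinates of one element of the base group of $\Lambda\wr(\Z/p^2\Z)$. Together with a generator of the top group, this element generates an infinite subgroup. So the following question seems to call for a different kind of enlargement.
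\begin{description}
\item[Q4] Is there an infinite simple $p$-group in which any two elements generate a finite subgroup?
\end{description}

\end{document}
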